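\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate,a4wide}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\title[A non-geodesic embedding of a ball quotient]
{A non-geodesic embedding of a smooth ball quotient in a compact
complex hyperbolic orbifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed a smooth compact quotient of the $2$-ball as a closed
subvariety of a compact quotient of the $4$-ball. The embedding lifts
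to an immersion between the balls, and is not totally geodesic. This
answers a question of Siu in the negative when the target lattice is
allowed to have torsion. In torsion-free covers of the target, the map
remains an embedding outside a finite set.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a question of Siu~\cite[p.~182]{siu}: must
a holomorphic embedding between compact ball quotients of dimension at
least two be totally geodesic? We construct a counterexample whose
source is a compact complex hyperbolic surface and whose target is a
compact complex hyperbolic orbifold of dimension four
(Theorem~\ref{thm:main}). The image meets the orbifold locus of the
target in finitely many points.

The known results on this question point in the other direction. Cao
and Mok~\cite{caomok} proved that a holomorphic immersion of a compact
$n$-ball quotient into an $N$-ball quotient is totally geodesic if
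$N<2n$, and To~\cite{to} extended this to finite volume. In arbitrary
codimension, Baldi, Miller, Stover and Ullmo~\cite{bmsu} reach the same
conclusion for immersions that send sufficiently many totally geodesic
subspaces into proper totally geodesic subvarieties. Du~\cite{du}
reaches it when the normal bundle is a sum of line bundles. Both papers
single out $(n,N)=(2,4)$ as the first open case.

There are, on the other hand, several surjective holomorphic maps
between ball quotients that are not coverings. They include Livn\'e's
fibrations~\cite{livne}, the maps between surfaces of Mostow and
Toledo~\cite{toledo}, the forgetful maps classified by
Deraux~\cite{forgetful}, and the map from a threefold onto a surface
due to Deroin and March\'e~\cite{deroinmarche}. None of them is an
immersion. From~\cite{toledo} and~\cite{forgetful} we take the
technique of writing down an algebraic map between two explicit
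quotients, and lifting it to the balls by comparing orbifold weights.

The theorem of Cao and Mok is dual to a theorem of Feder~\cite{feder}
on projective spaces. There the bound $N<2n$ is sharp, as the projected
Veronese surface in $\P^4$ shows. Our example is this very surface. We
give $\P^2$ and $\P^4$, after birational modifications, complex
hyperbolic orbifold structures for which the Veronese map is an
immersion in orbifold charts. The preimage of the surface in $\B^4$
then crosses itself along curves, and the main point is to remove the
torsion of the source without creating self-intersections. This is done
by a level structure modulo~$5$, together with a refinement that comes
from the Burau representation.

We do not settle Siu's question in the case where both quotients are
required to be manifolds. In that setting we obtain a non-geodesic
immersion that is injective outside a finite set. We prove in
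section~\ref{sec:manifolds} that its multiple points survive in every
smooth finite cover.

\section{Review of two ball quotients}

\subsection{Orbifold charts}

Let $\Gamma$ be a lattice in $PU(n,1)$. The \emph{weight} of a prime
divisor of $\Gamma\backslash\B^n$ is the ramification index of
$\B^n\to\Gamma\backslash\B^n$ above it. The following standard fact
allows us to replace germs of the ball by algebraic models.

\begin{lem}\label{lem:chart}
Let $z\in\B^n$, and let $U$ be a smooth germ with a finite map onto the
germ of $\Gamma\backslash\B^n$ at the image of $z$. Suppose that the
ramification index along each prime divisor of $U$ is the weight of its
image. Then $U$ is isomorphic to $(\B^n,z)$ over $\Gamma\backslash\B^n$.
\end{lem}

\begin{proof}
The normalization of a component of the fiber product is unramified in
codimension one over both germs. By purity of the branch locus, both
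projections are isomorphisms.
\end{proof}

We call such a germ $U$ a \emph{chart}. We write $B_n$ for the braid
group, $\sigma_i$ for its standard generators, and
$\Delta_k^2=(\sigma_1\cdots\sigma_{k-1})^k$.

Let $\mathfrak h=\{\eta\in\C^3:\sum\eta_i=0\}$. The group
$G_{16}=B_3/\langle\langle\sigma_1^5\rangle\rangle$ is an irreducible
reflection group of order $600$ acting on $\C^2$. There is an
isomorphism $\C^2/G_{16}\simeq\mathfrak h/S_3$ under which the quotient
map ramifies exactly above the discriminant, with index~$5$
(see~\cite{coxeter},~\cite{orliksolomon}).

\subsection{A Deligne-Mostow fourfold}\label{sec:dm}

Consider points $y_1,\dots,y_7$ on $\P^1$ with weights
$$\mu=(3,3,3,3,3,3,2)/10,$$
where points may coincide if their total weight is less than~$1$. No
sum of weights equals $1$, so the quotient $P$ of this configuration
space by $PGL_2$ is a smooth compact fourfold. We write $D_{ij}$ for
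the divisor $y_i=y_j$. The group $S_6$ permutes the first six points,
and its only non-trivial elements that fix a divisor pointwise are the
transpositions, $(ij)$ fixing $D_{ij}$.

\begin{thm}[\cite{dm}, \cite{mostow}]\label{thm:dm}
There is a cocompact lattice $\Lambda_0\subset PU(4,1)$ with
$\Lambda_0\backslash\B^4\simeq P/S_6$. The image of $D_{12}$ has weight
$5$, the image of $D_{67}$ has weight $2$, and all other divisors have
weight~$1$.
\end{thm}

Put $y_7=\infty$. The complement of these two divisors has orbifold
fundamental group $B_6/\langle\Delta_6^2\rangle$, and small loops
around them are given by $\sigma_1$ and $\Delta_5^2$. Hence
(see~\cite[\S2]{forgetful})
\begin{equation}\label{eq:pres}
\Lambda_0\simeq
B_6/\langle\langle\Delta_6^2,\ \sigma_1^5,\ \Delta_5^4\rangle\rangle .
\end{equation}

For $u\in P$, let $\Sigma_u$ be its stabilizer in $S_6$. Let
$W_u\lhd\Sigma_u$ be generated by the transpositions $(ij)$ with
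$u\in D_{ij}$. We need charts at two types of points.

\begin{enumerate}[(a)]
\item \emph{No three of the seven points coincide.} Choose local
coordinates that include an equation $d_{ij}$ of each $D_{ij}$ through
$u$, so that $(ij)\in W_u$ changes the sign of $d_{ij}$ and fixes the
other coordinates. A chart is obtained from $P/W_u$ by setting
$d_{ij}^2=w_{ij}^5$ for $i,j\le6$, and $d_{i7}=w_{i7}^2$.
\item \emph{The first six points form two triples.} Placing $y_7$ at
$\infty$ and the barycenters of the triples at $0$ and $1$ identifies
$(P,u)$ with $(\mathfrak h\times\mathfrak h,0)$. A chart is
$\C^2\times\C^2\to\mathfrak h/S_3\times\mathfrak h/S_3=P/W_u$.
\end{enumerate}

In both cases the chart is Galois over $P/W_u$. If $\tilde u\in\B^4$
lies above $u$, we denote the Galois group by $R_{\tilde u}$, and we
have an exact sequence
\begin{equation}\label{eq:stab}
1\to R_{\tilde u}\to\Stab_{\Lambda_0}(\tilde u)\to\Sigma_u/W_u\to1 .
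\end{equation}

\subsection{The icosahedral surface}\label{sec:ico}

Let $\phi=(1+\sqrt5)/2$, and consider the following linear forms in
$x=(p,q,r)\in\C^3$:
$$
\ell_1=\phi p-q,\quad \ell_2=\phi p+q,\quad \ell_3=r-\phi q,\quad
\ell_4=r+\phi q,\quad \ell_5=\phi r-p,\quad \ell_6=\phi r+p .
$$
The $\pm\ell_i$ are the vertices of a regular icosahedron. Its symmetry
group $A_5\times\{\pm1\}$ is the reflection group of type $H_3$. We
embed $A_5$ in $S_6$ through its action on the $\ell_i^2$.

The $15$ mirrors give $15$ lines in $\P^2$, each fixed by an involution
of $A_5$. These involutions are double transpositions in $S_6$. The two
that exchange $i$ and $j$ fix the lines $\ell_i\pm\ell_j=0$, whose
intersection lies on no other line. The arrangement has $15$ double
points, $10$ triple points and $6$ quintuple points. Each kind forms
one orbit, and representatives are given by the vertices of a Weyl
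chamber:
\begin{equation}\label{eq:values}
\begin{array}{l|l|l}
\text{double}&x_2=(0,0,1)&(\ell_i)=(0,0,1,1,\phi,\phi)\\
\text{triple}&x_3=(0,1,\phi^2)&(\ell_i)=(-1,1,1,\phi^3,\phi^3,\phi^3)\\
\text{quintuple}&x_5=(\phi^{-1},0,1)&(\ell_i)=(1,1,1,1,1,\sqrt5).
\end{array}
\end{equation}

Let $S$ be the blow-up of $\P^2$ at the quintuple points. Its
exceptional curves $E_1,\dots,E_6$ are numbered like the axes of the
icosahedron, so that $E_6$ lies above $x_5$. From now on, a \emph{line}
is the strict transform of one of the $15$ lines. The next statement is
the case $H_3$, $p=5$ of the construction of Couwenberg, Heckman and
Looijenga.

\begin{thm}[{\cite[Theorem~6.2 and the final tables]{chl}}]
\label{thm:chl}
There is a cocompact lattice $\Gamma_0\subset PU(2,1)$ with
$\Gamma_0\backslash\B^2\simeq S/A_5$. The image of the lines has weight
$5$, the image of the $E_i$ has weight $2$, and all other curves have
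weight~$1$.
\end{thm}

In their notation, $\kappa=3/5$ on the lines, $9/10$ at the triple
points and $3/2$ at the quintuple points; see
also~\cite[\S3]{volumes}.

For $x\in S$, let $A_x$ be its stabilizer in $A_5$. Let $A'_x\lhd A_x$
be generated by the involutions whose lines contain $x$. If $x$ lies on
a line, then $A_x=A'_x$.

Charts are obtained from $S/A'_x$ as before. At a triple point we use
$\C^2\to\mathfrak h/S_3$. Elsewhere we choose coordinates in which
$A'_x$ acts by sign changes, and set $s^2=w^5$ for each line $s=0$
through $x$, and $\epsilon=w^2$ for an exceptional curve $\epsilon=0$.
For $z\in\B^2$ above $x$, we denote by $R_z$ the Galois group of the
chart over $S/A'_x$. Then $\Stab_{\Gamma_0}(z)/R_z\simeq A_x/A'_x$.

\section{The Veronese map}

We relate the two quotients by the rational map
\begin{equation}\label{eq:nu}
\nu(x)=\bigl(\ell_1(x)^2,\dots,\ell_6(x)^2,\infty\bigr).
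\end{equation}
It sends curves of weight $5$ into divisors of weight $5$, and curves
of weight $2$ into divisors of weight $2$. Our main result is obtained
by passing to suitable finite covers.

\begin{thm}\label{thm:main}
There exist a torsion-free cocompact lattice $\Gamma\subset PU(2,1)$, a
cocompact lattice $\Lambda\subset PU(4,1)$, a homomorphism
$\rho:\Gamma\to\Lambda$ and a $\rho$-equivariant holomorphic immersion
$F:\B^2\to\B^4$ with the following properties.
\begin{enumerate}[(i)]
\item The induced map
$f:\Gamma\backslash\B^2\to\Lambda\backslash\B^4$ is a closed embedding.
\item The immersion $F$ is not totally geodesic.
\item The group $\Stab_\Lambda(F(z))$ is trivial, except for $z$ in
finitely many $\Gamma$-orbits, where it has order~$5$.
\item If $\Lambda'\subset\Lambda$ is torsion-free of finite index, the
induced immersion of compact manifolds
$\rho^{-1}(\Lambda')\backslash\B^2\to\Lambda'\backslash\B^4$ is
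injective outside a finite set.
\end{enumerate}
\end{thm}

\subsection{Extension to the blow-up}

\begin{lem}\label{lem:nu}
The map $\nu$ extends to an $A_5$-equivariant holomorphic immersion
$S\to P$. For $i,j\le6$, the divisor $\nu^*D_{ij}$ is the sum of the two
lines $\ell_i=\pm\ell_j$, and $\nu^*D_{i7}=E_i$. The point $\nu(x)$ is
of type~(b) if $x$ is a triple point, and of type~(a) otherwise.
\end{lem}

\begin{proof}
The $\ell_i^2$ form a basis of the space of quadratic forms, and all
have the same trace. So the sextuple $(\ell_i(x)^2)$ modulo
translations is linearly equivalent to the symmetric matrix $xx^t$
modulo scalar matrices. A matrix of rank at most two is scalar only if
it is zero. Applying this to $xx^t$ and to $xv^t+vx^t-cxx^t$ shows that
\eqref{eq:nu} defines an immersion of $\P^2$ into the space $\P^4$ of
non-constant sextuples modulo affine maps. Away from the quintuple
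points, the remaining assertions follow from~\eqref{eq:values} and from
$\ell_i^2-\ell_j^2=(\ell_i-\ell_j)(\ell_i+\ell_j)$.

Near $E_6$, write $x=x_5+\epsilon\xi$ with $\ell_6(\xi)=0$. After the
affine map $y\mapsto(y-1)/(2\epsilon)$, the configuration $\nu(x)$ is
$$
y_k=\ell_k(\xi)+\tfrac12\epsilon\,\ell_k(\xi)^2\quad(k\le5),\qquad
y_6=2/\epsilon,\qquad y_7=\infty .
$$
In suitable coordinates $(u,v)$ for $\xi$, the five numbers
$\ell_k(\xi)$ are, up to order,
\begin{equation}\label{eq:pentagon}
\zeta^ku+\zeta^{-k}v,\qquad k\in\Z/5,\quad \zeta=e^{2\pi i/5}.
\end{equation}
No three of them coincide. Hence $\nu$ extends holomorphically to
$\epsilon=0$, with values of type~(a). The extension is transverse to
$D_{67}$, and its restriction to $E_6$ is given by the linear
embedding~\eqref{eq:pentagon}, so it is an immersion.
\end{proof}

\subsection{Comparison of the symmetry groups}

\begin{lem}\label{lem:symm}
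Suppose that $\tau\nu(x)=\nu(x')$, with $x,x'\in S$ and $\tau\in S_6$.
Then either $x$ and $x'$ are both triple points, or there is $g\in A_5$
with $gx=x'$ and $g^{-1}\tau\in W_{\nu(x)}$.

In particular, $S/A_5\to P/S_6$ is injective, and
$\Sigma_{\nu(x)}=A_xW_{\nu(x)}$ unless $x$ is a triple point.
\end{lem}

\begin{proof}
Suppose first that $x$ lies on an exceptional curve. Then so does $x'$,
and using $A_5$ we may assume that both lie on $E_6$, so that $\tau$
fixes $6$. The quintuples~\eqref{eq:pentagon} have sum zero. After
rescaling $(u',v')$, the permutation $\tau$ therefore carries the
quintuple of $x$ exactly to that of $x'$. The second and fifth power
sums of~\eqref{eq:pentagon} are $10uv$ and $5(u^5+v^5)$. These generate
the invariants of the dihedral group, so $(u',v')=g(u,v)$ for some $g$
in that group. Then $g^{-1}\tau$ fixes the quintuple of $x$, and so
lies in $W_{\nu(x)}$.

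Otherwise, represent $x$ and $x'$ by vectors in $\C^3$. We use the
classical Jacobi sextic~\cite[Part~II]{klein}. The ring of invariants
of the reflection group $H_3$ has generators $A,B,C$ of degrees
$2,6,10$, with $10A=\sum\ell_i^2$, such that
$$
j_x(t):=\prod_{i=1}^6\bigl(t+A-\ell_i(x)^2\bigr)
=t^6-4At^5+10Bt^3-Ct+5B^2-AC .
$$
Write $A',B',C'$ for the values of the invariants at $x'$. After
rescaling $x'$, the sextuples $\tau\cdot(\ell_i(x)^2)$ and
$(\ell_i(x')^2)$ differ by a translation, so $j_{x'}(t)=j_x(t+s)$ for
some $s\in\C$.

If $s=0$, the invariants of $x$ and $x'$ agree, and $x'=\pm gx$ with
$g\in A_5$. The two sextuples have the same sum, so they are equal.
Thus $g^{-1}\tau$ fixes $(\ell_i(x)^2)$, and lies in $W_{\nu(x)}$.

If $s\ne0$, rescale both vectors so that $s=1$. The coefficients of
$t^4$ and $t^2$ in $j_x(t+1)$ vanish:
$$15-20A=0,\qquad 15-40A+30B=0 .$$
So $A=3/4$ and $B=1/2$. The coefficients of $t^5$, $t^3$ and $t$ now
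give $A'=-3/4$, $B'=-1/2$ and $C'=C-6$. The constant terms give
$17-7C=3C-13$, that is, $C=3$. Therefore
$$j_x(t)=t^6-3t^5+5t^3-3t-1=(t^2-t-1)^3,$$
and $x$ and $x'$ are triple points by Lemma~\ref{lem:nu}.
\end{proof}

\subsection{Lifting to the balls}

\begin{prop}\label{prop:lift}
The map $S/A_5\to P/S_6$ lifts to a holomorphic immersion
$F:\B^2\to\B^4$, equivariant under a homomorphism
$\rho:\Gamma_0\to\Lambda_0$. This immersion is not totally geodesic.
\end{prop}

\begin{proof}
We first lift $S/A'_x\to P/W_{\nu(x)}$ to the charts. Suppose that $x$
is not a triple point. By Lemma~\ref{lem:nu}, each $d_{ij}$ pulls back
to a product of one or two of the coordinates $s,\epsilon$, times an
$A'_x$-invariant unit. The other coordinates on $P$ pull back to
$A'_x$-invariant functions. Extracting roots of the units, we get lifts
of the following form, where the $\alpha_i$ are units and $*$ stands
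for holomorphic functions:
$$
\begin{array}{l|l}
x\text{ lies on}&\text{lift}\\ \hline
\text{one line only}&(w,t)\mapsto(\alpha_1w,\alpha_2w,*,*)\\
\text{one }E_i\text{ only}&(w,t)\mapsto(\alpha_1w,*,*,*)\\
\text{a line and an }E_i&
 (w_1,w_2)\mapsto(\alpha_1w_1,\alpha_2w_1,\alpha_3w_2,*)\\
\text{two lines}&
 (w_1,w_2)\mapsto(\alpha_1w_1,\alpha_2w_2,\alpha_3w_1w_2,*).
\end{array}
$$
The last two maps are visibly immersions. So are the first two, because
$\nu$ is an immersion on the curve $w=0$. If $x$ lies on none of these
curves, the lift is $\nu$ itself.

At a triple point, $\nu$ is an $S_3$-equivariant map to
$\mathfrak h\times\mathfrak h$. The three differences within either
triple vanish simply along the three lines through $x$. So both
components of $\nu$ are local biholomorphisms. They descend to
isomorphisms $S/A'_x\to\mathfrak h/S_3$ that respect the discriminants,
and these lift to isomorphisms of charts. Thus the lift of $\nu$ has
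the form
\begin{equation}\label{eq:graph}
(F_1,F_2):(\C^2,0)\to(\C^2\times\C^2,0),\qquad
F_1,F_2\text{ local biholomorphisms}.
\end{equation}

By Lemma~\ref{lem:symm}, a general point of $\nu(S)$ has trivial
stabilizer in $S_6$, so the points of $\B^4$ above it have trivial
stabilizer in $\Lambda_0$. Two lifts of $\B^2\to P/S_6$ on a connected
open set therefore differ by a unique element of $\Lambda_0$. The germs
of lifts form a covering of $\B^2$, which is trivial. This gives $F$,
and $\rho$ is defined by $F\circ\gamma=\rho(\gamma)\circ F$.

Finally, consider the last row of the table. The zero set of the third
coordinate is the mirror of a reflection in $\Lambda_0$, so it is
totally geodesic. The image of $F$ is tangent to this mirror at the
origin, but is not contained in it. This is impossible for a totally
geodesic submanifold.
\end{proof}

Since $F$ is an immersion, $\rho$ is injective on each
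$\Stab_{\Gamma_0}(z)$. It maps $R_z$ into $R_{F(z)}$, and induces the
natural map $A_x/A'_x\to\Sigma_{\nu(x)}/W_{\nu(x)}$, where $x$ lies
below $z$. We call $z$ a \emph{triple point} if $x$ is one.
Lemma~\ref{lem:symm} and~\eqref{eq:stab} give
\begin{equation}\label{eq:product}
\Stab_{\Lambda_0}(F(z))=R_{F(z)}\cdot\rho(\Stab_{\Gamma_0}(z))
\qquad\text{if $z$ is not a triple point.}
\end{equation}

To describe $\rho$ explicitly, set
$$
a=\sigma_1\sigma_3,\quad b=\sigma_2\sigma_4,\quad c=\sigma_1\sigma_5,
\qquad G=\langle\sigma_1,\sigma_2\rangle,\quad
G'=\langle\sigma_5,\sigma_4\rangle .
$$

\begin{lem}\label{lem:groups}
We can choose $F$ so that $\rho(\Gamma_0)=\langle a,b,c\rangle$, and so
that every point of $\B^2$ is $\Gamma_0$-equivalent to a point $z$ as in
the following table.
$$
\begin{array}{c|c|c}
\text{number of lines through }x&R_{F(z)}&\rho(R_z)\\ \hline
0&1&1\\
1&\langle\sigma_1,\sigma_3\rangle\simeq(\Z/5)^2&\langle a\rangle\\
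2&\langle\sigma_1,\sigma_3,\sigma_5\rangle\simeq(\Z/5)^3&
  \langle a,c\rangle\\
3&G\times G'\simeq G_{16}\times G_{16}&\langle b,c\rangle
\end{array}
$$
If $x$ lies on an exceptional curve, both groups must be multiplied by
the same group of order two, generated by a conjugate of $\Delta_5^2$.
\end{lem}

\begin{proof}
By~\eqref{eq:values}, the inequalities
$|\ell_1|\le\ell_2\le\dots\le\ell_6$ hold on the triangle $x_2x_3x_5$,
strictly in its interior. So $\nu$ maps the interior into the real
chamber $y_1<\dots<y_6$. On the three sides we have
$$
x_2x_5:\ y_1=y_2,\ y_3=y_4;\qquad x_3x_5:\ y_2=y_3,\ y_4=y_5;\qquad
x_2x_3:\ y_1=y_2,\ y_5=y_6 ,
$$
and in each case both differences vanish simply. The half turns around
the three sides are therefore sent to the braids $a$, $b$ and $c$.
These half turns generate the Artin group of type $H_3$, and hence its
quotient $\Gamma_0$.

Choose $F$ to map a lift of the open triangle into the lift of the real
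chamber used for~\eqref{eq:pres}. Above $x_2$, $x_3$ and the open
sides, the group $R_{F(z)}$ is then generated by the $\sigma_i$ with
$y_i=y_{i+1}$. This gives the table at those points.

The preimage of the lines in $\B^2$ is a union of complex geodesics,
permuted transitively by $\Gamma_0$. Along each of them, away from the
double and triple points, the subgroups of $R_z$ and $R_{F(z)}$
generated by the reflections of order five are constant. This gives the
second row in general. The last assertion follows from the local
formulas in Proposition~\ref{prop:lift}.
\end{proof}

\subsection{A check modulo five}

Let $\pi=\zeta-1$, so that $\Z[\zeta]/\pi=\F_5$. The reduced Burau
representation with parameter $-\zeta$ acts on $\Z[\zeta]^5$ by
$$
\sigma_ie_{i-1}=e_{i-1}+e_i,\qquad \sigma_ie_i=\zeta e_i,\qquad
\sigma_ie_{i+1}=e_{i+1}-\zeta e_i ,
$$
the other basis vectors being fixed. The braid $\Delta_k^2$ acts by
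$(-\zeta)^k$ on the span of $e_1,\dots,e_{k-1}$, and trivially on the
quotient. Thus $\sigma_1^5=\Delta_5^4=1$ and $\Delta_6^2=\zeta$ in this
representation. By~\eqref{eq:pres}, we obtain a homomorphism
\begin{equation}\label{eq:burau}
\Lambda_0\to GL_5(\Z[\zeta])/\langle\zeta\rangle .
\end{equation}

Modulo $\pi$, the vector $e_0=e_1+e_3+e_5$ is invariant. Let
$V=\F_5^5/\F_5e_0$, with basis $e_1,\dots,e_4$, and let
$$\psi:\Lambda_0\to GL(V)$$
be the resulting representation. It is the monodromy on the first
homology, with coefficients in $\F_5$, of the genus two curve branched
at $y_1,\dots,y_6$ (see~\cite{acampo}). Note that
$\psi(\Delta_5^2)=-1$.

Define $N\in\End(V)$ by
$$
Ne_1=-e_1-2e_3,\quad Ne_2=e_2-2e_4,\quad Ne_3=-2e_1+e_3,\quad
Ne_4=-2e_2-e_4 .
$$
We have $V=V_1\oplus V_2$, where $V_1$ has basis $e_1,e_2$ and $V_2$
has basis $e_5,-e_4$. With respect to these bases,
\begin{equation}\label{eq:blocks}
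N=\begin{pmatrix}I&2I\\2I&-I\end{pmatrix}.
\end{equation}
The group $G$ acts trivially on $V_2$, and $G'$ acts trivially on
$V_1$. The matrices of $\sigma_1,\sigma_2$ on $V_1$ are the same as
those of $\sigma_5,\sigma_4$ on $V_2$, and they generate $SL_2(\F_5)$.

\begin{dfn}
We denote by $H$ the group of $g\in\Lambda_0$ such that $\psi(g)$
commutes with $N$. We set $T=(\sigma_1\sigma_2)^6$ and
$T'=(\sigma_4\sigma_5)^6$.
\end{dfn}

In the Burau representation, $T$ is multiplication by $\zeta$ on the
span of $e_1,e_2$. The vectors fixed by $G$ form a complement of this
span, because the relevant $2\times2$ determinant is the unit
$\zeta^2-\zeta+1$. Hence
\begin{equation}\label{eq:T}
T=1+\pi p_1,\qquad\text{and likewise}\qquad T'=1+\pi p_2,
\end{equation}
where $p_1$ and $p_2$ are projections. Modulo $\pi$ they kill $e_0$,
and induce the two projections of $V_1\oplus V_2$. In particular $T$
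generates the kernel of $G\to SL_2(\F_5)$, which has order $600/120=5$.
The same holds for $T'$ in $G'$.

\begin{prop}\label{prop:H}
We have $\rho(\Gamma_0)\subset H$. If $z$ is not a triple point, then
$$\Stab_H(F(z))=\rho(\Stab_{\Gamma_0}(z)),$$
and $\psi$ is injective on this group. For the triple point $z$ of
Lemma~\ref{lem:groups},
$$\Stab_H(F(z))=\rho(\Stab_{\Gamma_0}(z))\times\langle T\rangle,$$
and the kernel of $\psi$ on this group is $\langle T,T'\rangle$.
\end{prop}

\begin{proof}
The elements $b$ and $c$ have equal diagonal blocks, so they commute
with~\eqref{eq:blocks}. The operator $n=\psi(a)-1$ kills $e_1$ and
$e_3$, and satisfies $ne_2=e_3-e_1$ and $ne_4=-e_3$. Both $nN$ and $Nn$
kill $e_1$ and $e_3$, and send $e_2$ to $-e_1+3e_3$ and $e_4$ to
$2e_1-e_3$. This proves the first assertion.

Suppose that $z$ is not a triple point. We may assume that it is as in
Lemma~\ref{lem:groups}. Then either $\rho(R_z)=R_{F(z)}$, or
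$\rho(R_z)$ has index five in $R_{F(z)}$ and $\sigma_1\in R_{F(z)}$.
But $\sigma_1\notin H$, since the image of $\psi(\sigma_1)-1$ is
$\F_5e_1$, which $N$ does not preserve. So
$H\cap R_{F(z)}=\rho(R_z)$, and the formula for the stabilizer follows
from~\eqref{eq:product}.

The representation $\psi$ is injective on $R_{F(z)}$. Indeed
$\psi(\Delta_5^2)=-1$, and the operators $\psi(\sigma_i)-1$ for
$i=1,3,5$ are linearly independent, with all products zero. If $x$ lies
on a line, then $\Stab_{\Gamma_0}(z)=R_z$ and we are done. Otherwise
$y_1,\dots,y_6$ are distinct. An element $g$ of the stabilizer then
induces a projective symmetry of these six points, and $\psi(g)$ is the
action on homology of one of its two lifts to the genus two curve. The
automorphism group of this curve acts faithfully on its homology
modulo~$5$ (see~\cite[\S6.4]{primer}). If $\psi(g)=1$, the symmetry is
therefore trivial, so $g\in R_{F(z)}$ and $g=1$.

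Now let $z$ be the triple point. An element of
$\Stab_{\Lambda_0}(F(z))$ outside $G\times G'$ exchanges the two
triples. It conjugates $G$ to $G'$, so it exchanges $V_1$ and $V_2$. It
cannot commute with $N$, whose diagonal blocks are $I$ and $-I$. An
element $(g,g')\in G\times G'$ lies in $H$ exactly when $g$ and $g'$
have the same image in $SL_2(\F_5)$. Since
$\rho(\Stab_{\Gamma_0}(z))=\langle b,c\rangle$ is the diagonal subgroup,
the last two assertions follow.
\end{proof}

\begin{rk}
The matrix~\eqref{eq:blocks} has square $5$ over $\Z$. The existence of
such an operator is to be expected from Hirzebruch's description of the
icosahedral plane as a Hilbert modular surface for
$\mathbb Q(\sqrt5)$~\cite{hirzebruch}, which we do not otherwise use.
\end{rk}

\subsection{The embedding}

In view of Proposition~\ref{prop:H}, we look for a normal subgroup of
$H$, contained in $\ker\psi$, that contains $T$ but not $TT'$. We find
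it by reducing~\eqref{eq:burau} modulo $\pi^2$.

Let $K$ be the group of $g\in\Lambda_0$ whose image
in~\eqref{eq:burau} has a representative $1+\pi m$ with
$me_0\equiv0\pmod\pi$. It is normal and of finite index in $\Lambda_0$.
Multiplying by $\zeta$ adds the identity to $m$ modulo $\pi$, so this
representative is unique. Let $J(g)\in\End(V)$ be the endomorphism
induced by $m$. Then $J$ is a homomorphism from $K$ to the additive
group $\End(V)$, and
$$J(hgh^{-1})=\psi(h)J(g)\psi(h)^{-1}\qquad(h\in\Lambda_0).$$

\begin{dfn}
We set
$$
\Lambda=\{g\in K:\ \tr\bigl((1-N)J(g)\bigr)=0\},\qquad
\Gamma=\rho^{-1}(\Lambda).
$$
\end{dfn}

These groups have finite index in $\Lambda_0$ and $\Gamma_0$. Moreover
$\Lambda\subset\ker\psi\subset H$, and $\Lambda$ is normal in $H$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(ii) is contained in Proposition~\ref{prop:lift}. For the other
parts, note that $\rho(\Gamma_0)$ normalizes $\Lambda$. In statements
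about triple points we may therefore take the one of
Lemma~\ref{lem:groups}.

By~\eqref{eq:blocks} and~\eqref{eq:T}, the elements $T$ and $T'$ lie in
$K$, and
$$\tr\bigl((1-N)J(T^iT'^j)\bigr)=4j .$$
Proposition~\ref{prop:H} now shows that $\Stab_\Lambda(F(z))$ is
$\langle T\rangle$ at the triple point, and is trivial if $z$ is not a
triple point. This proves~(iii). In both cases
\begin{equation}\label{eq:key}
\Stab_H(F(z))=\rho(\Stab_{\Gamma_0}(z))\times\Stab_\Lambda(F(z)).
\end{equation}
Since $\rho$ is injective on $\Stab_{\Gamma_0}(z)$, it follows that
$\Gamma$ acts freely on $\B^2$. Hence $\Gamma$ is torsion-free.

Next, suppose that $F(z')=\lambda F(z)$ with $\lambda\in\Lambda$. By
Lemma~\ref{lem:symm}, $z'=\gamma z$ for some $\gamma\in\Gamma_0$. Then
$\rho(\gamma)^{-1}\lambda$ lies in $\Stab_H(F(z))$. By~\eqref{eq:key},
after multiplying $\gamma$ on the right by an element of
$\Stab_{\Gamma_0}(z)$, we have
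\begin{equation}\label{eq:coset}
\rho(\gamma)\in\lambda\cdot\Stab_\Lambda(F(z)).
\end{equation}
So $\gamma\in\Gamma$, and $f$ is injective. If $z$ is not a triple
point, \eqref{eq:coset} says that $\rho(\gamma)=\lambda$. Applied to
$\lambda\in\Lambda'$, this proves~(iv).

It remains to see that $f$ is an embedding near each point. Away from
the triple points, the ball maps locally biholomorphically to
$\Lambda\backslash\B^4$, and $F$ is an immersion. At the triple point,
$T$ acts trivially on the second factor of the chart. The germ of
$\Lambda\backslash\B^4$ is therefore
$(\C^2/\langle T\rangle)\times\C^2$. By~\eqref{eq:graph}, the
composition of $f$ with the second projection is a local
biholomorphism, so $f$ is locally a graph. As $\Gamma\backslash\B^2$ is
compact, $f$ is a closed embedding.
\end{proof}

\section{Maps between manifolds}\label{sec:manifolds}

We conclude by determining the multiple points in part~(iv) of
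Theorem~\ref{thm:main}.

\begin{prop}\label{prop:five}
Let $\Lambda'\subset\Lambda$ be torsion-free of finite index, and let
$\Gamma'=\rho^{-1}(\Lambda')$. The image of $\Gamma'\backslash\B^2$ in
$\Lambda'\backslash\B^4$ is singular exactly at the images of the
triple points. At each of them it consists of five smooth, pairwise
transverse branches.
\end{prop}

\begin{proof}
We claim that $T\in\rho(\Gamma_0)$. Let
$L_k=\sigma_{k-1}\cdots\sigma_1^2\cdots\sigma_{k-1}
=\Delta_k^2\Delta_{k-1}^{-2}$. Since $(ab)^5=\Delta_5^2$, and
$\Delta_6^2=1$ in $\Lambda_0$, the group $\rho(\Gamma_0)$ contains
$$
L_6,\qquad c^{-1}L_6c=L_5\sigma_5^2,\qquad
b^{-1}L_5\sigma_5^2b=L_4\sigma_4\sigma_5^2\sigma_4 .
$$
The product of these three elements is
$$
L_6L_5L_4\cdot\sigma_5^2\sigma_4\sigma_5^2\sigma_4
=(\sigma_1\sigma_2)^{-3}(\sigma_4\sigma_5)^3,
$$
whose square is $T^{-1}T'$. We also have $TT'=(cb)^6$. So $T^2$ lies in
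$\rho(\Gamma_0)$, and the claim follows because $T$ has order five.

Let $z$ be a triple point, and write $H_z=\Stab_H(F(z))$. By the claim
and Proposition~\ref{prop:H}, $H_z\subset\rho(\Gamma_0)$. The points of
$\Gamma'\backslash\B^2$ with the same image as $z$ correspond to
$$
\Gamma'\backslash\rho^{-1}(\Lambda'H_z)/\Stab_{\Gamma_0}(z)
\simeq H_z/\rho(\Stab_{\Gamma_0}(z)),
$$
where we have used that $\Lambda'$ is torsion-free. This set has five
elements. In the chart, the corresponding branches are the images
of~\eqref{eq:graph} under the powers of $T$. The element $T$ is central
in $G$, so it acts on the first factor by a primitive fifth root of
unity. The five tangent planes are therefore pairwise transverse. There
are no other multiple points, by the proof of
Theorem~\ref{thm:main}(iv).
\end{proof}

The five branches are already present in $F(\B^2)\subset\B^4$. A
counterexample to Siu's question in which both quotients are manifolds
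would therefore require a different map $F$.

\end{document}
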